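\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\e{\varepsilon}
\def\vg{\mathbf{g}}
\def\vr{\mathbf{r}}
\def\vv{\mathbf{v}}
\def\vc{\mathbf{c}}
\def\ve{\mathbf{e}}
\def\vm{\mathbf{m}}
\def\oH{\overline{H}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Stochastic heat equation with stable white noise and singular drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the stochastic heat equation on $\bR^d$ with an additive $\alpha$-stable space-time white noise, where $1<\alpha\leq 2$ and $\alpha<1+2/d$. The drift is a distribution in the Besov space $\cC^{\beta}$, evaluated at the solution. We prove strong existence and pathwise uniqueness for $\beta>\frac12-\frac{\alpha}{d+2-d\alpha}$. For the Gaussian noise, this condition reads $\beta>-3/2$, so pathwise uniqueness extends from the known range $\beta>-1$ to the whole range in which weak solutions have been constructed. For $\alpha<2$, it follows that the equation has a unique strong solution for every bounded measurable drift. We show that the last statement is false for every $\alpha<1$.
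\end{abstract}

\noindent {\em MSC 2020:} Primary 60H15; Secondary 60H50, 60G52

\vspace{1mm}

\noindent {\em Keywords:} stochastic heat equation, stable white noise, regularization by noise, pathwise uniqueness

\section{Introduction}

A differential equation with an irregular drift may have many solutions, or none. It has been known since the work of Zvonkin \cite{zvonkin} that adding a Brownian noise can remove both problems. In the random field theory of stochastic partial differential equations (SPDEs) of Walsh \cite{walsh}, the corresponding result is due to Gy\"ongy and Pardoux \cite{GP}: the heat equation on an interval, driven by Gaussian space-time white noise, has a unique strong solution for any bounded measurable drift. Their proof uses Girsanov's theorem, which cannot remove a drift from a pure-jump noise.

The same question has been studied for evolution equations in Hilbert spaces. For instance, \cite{SXX} treats H\"older continuous drifts and a cylindrical noise whose Fourier modes are independent stable processes. When $\alpha<2$, that noise is different from the white noise considered here.

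For scalar stochastic differential equations (SDEs) driven by a symmetric $\alpha$-stable process, much more is known. Tanaka, Tsuchiya and Watanabe \cite{TTW} proved that pathwise uniqueness holds for bounded measurable drifts if $\alpha>1$, and can fail if $\alpha<1$. For $\alpha>1$, the drift may even be a distribution of regularity $\beta>(1-\alpha)/2$; see \cite{BC} for $\alpha=2$ and \cite{ABM} for $\alpha<2$. Before describing the situation for the heat equation, we fix the notation.

Let $(\Omega,\cF,(\cF_t)_{t\geq 0},\bP)$ be a filtered probability space satisfying the usual conditions. For $\alpha\in(0,1)\cup(1,2)$, the {\em $\alpha$-stable white noise} is given on Borel sets $A\subset\bR_+\times\bR^d$ of finite Lebesgue measure $|A|$ by
\[
L(A)=\int_{A\times\bR}\xi\,\widetilde J(dt,dx,d\xi)\ \ \mbox{if $\alpha>1$},\qquad
L(A)=\int_{A\times\bR}\xi\, J(dt,dx,d\xi)\ \ \mbox{if $\alpha<1$}.
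\]
Here $J$ is a Poisson random measure of intensity $dtdx\nu(d\xi)$, $\widetilde J$ is its compensated version, and
\[
\nu(d\xi)=\big(c_+1_{\{\xi>0\}}+c_-1_{\{\xi<0\}}\big)|\xi|^{-\alpha-1}d\xi,\qquad c_{\pm}\geq 0,\quad c_++c_->0.
\]
For $\alpha=2$, $L$ is the Gaussian white noise. We assume that $L$ is adapted, and that its restriction to $(s,\infty)\times\bR^d$ is independent of $\cF_s$.

We write $z=(t,x)$ for space-time points. Let $g(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$ for $t>0$, and $g(t,x)=0$ for $t\leq 0$. We denote the heat semigroup by $P_t$, and we set
\[
(g\star f)(z)=\int_{\bR_+\times\bR^d}g(z-z')f(z')dz',\qquad
Z^s(z)=\int_{(s,\infty)\times\bR^d}g(z-z')L(dz').
\]
The second integral exists if and only if $\alpha<1+2/d$ (see Chapter 3 of \cite{ST} for stable integrals). In this case, $Z^s(t,x)$ has the same law as $(t-s)^HZ^0(1,0)$, where
\[
H=\frac{d+2}{2\alpha}-\frac d2>0.
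\]
Note that $H<1$ if and only if $\alpha>1$. The field $Z^0$ is adapted and continuous in probability, and we work with a predictable modification of it.

\medskip

This article is about the equation
\begin{equation}
\label{heat}
\begin{cases}
\dfrac{\partial u}{\partial t}(t,x)=\dfrac12\Delta u(t,x)+b\big(t,x,u(t,x)\big)+\dot L(t,x), & t>0,\ x\in\bR^d,\\[2mm]
u(0,x)=u_0(x), & x\in\bR^d.
\end{cases}
\end{equation}
The function $u_0$ is bounded and measurable, and $b(z,\cdot)$ belongs to the Besov space $\cC^\beta=B^{\beta}_{\infty,\infty}(\bR)$, with $\beta<0$ (see Appendix \ref{app-besov}). Let $p_t$ be the heat kernel on $\bR$, and let
\[
b_k(z,\cdot)=b(z,\cdot)*p_{1/k},\qquad V(t,x)=P_tu_0(x)+Z^0(t,x).
\]
We abbreviate the field $b_k(z,u(z))$ by $b_k(u)$. For a predictable field $X$ with $X(0,\cdot)=0$, we define
\[
[X]_T=\sup_{0\leq s<t\leq T}\ \sup_{x\in\bR^d}\frac{\|X(t,x)-P_{t-s}X(s,\cdot)(x)\|_2}{(t-s)^{\kappa}},\qquad \kappa=\frac{1+H}{2},
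\]
where $\|\cdot\|_2$ is the norm in $L^2(\Omega)$. A predictable field $u=V+\varphi$ is a {\bf solution} of \eqref{heat} if
\begin{equation}
\label{def-sol}
\mbox{$[\varphi]_T<\infty$ for all $T$,\quad and \quad $(g\star b_k(u))(z)\to\varphi(z)$ in probability for all $z$.}
\end{equation}
This definition is modelled on that of \cite{ABLM}, where uniqueness is also stated under a bound of this type on the increments. For bounded $b$, it is equivalent to the usual integral equation (Theorem \ref{th-bdd}). A solution is {\em strong} if it is adapted to the augmented filtration of $L$.

For the Gaussian noise ($\alpha=2$, $d=1$, $H=1/4$), Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} used the stochastic sewing lemma of \cite{le} to prove strong existence and pathwise uniqueness for $\beta>-1$, and in some borderline spaces which contain the finite measures. They also constructed weak solutions for $\beta>-3/2$. Butkovsky and Mytnik \cite{BM} then proved uniqueness in law for $\beta>-3/2$. These works leave open strong existence and pathwise uniqueness for general $b\in\cC^\beta$ with $-3/2<\beta\leq-1$.

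For the stable noise, solutions of equations on $\bR^d$ with Lipschitz coefficients were constructed by Chong \cite{chong} for the heat equation, and by Balan \cite{balan} for the wave equation. We are not aware of an analogue of the Gy\"ongy--Pardoux theorem for any $\alpha<2$.

\medskip

The first goal of this article is to settle both questions. Theorem \ref{th-main} gives strong existence and pathwise uniqueness for \eqref{heat} whenever $1<\alpha\leq2$, $\alpha<1+2/d$ and
\[
\beta>\beta_c:=\frac12-\frac1{2H}=\frac12-\frac{\alpha}{d+2-d\alpha}.
\]
For the Gaussian noise, $\beta_c=-3/2$. Taking formally $d=0$, we find the exponent $(1-\alpha)/2$ of \cite{ABM,BC}.

Our method has some resemblance to that of \cite{balan}, which goes back to \cite{chong}. In these articles, the jumps are truncated at a level which depends on their position, chosen so that a series indexed by the cells of a partition converges. The equation is then iterated, and the resulting multiple integrals are summed. We also separate the jumps at a level which varies from cell to cell. However, instead of removing the jumps above this level, we integrate by parts with respect to their sizes, in the spirit of Bismut \cite{bismut}. With cells that shrink near the boundary of a small cylinder, these jumps can reproduce the effect of a point source on everything outside the cylinder (Lemma \ref{lem-ibp}). This takes the place of Girsanov's theorem. It allows us to sum the iterated equation, and to show that the {\em mean} of the solution is stable under rough perturbations of the drift (Theorem \ref{th-mean}). The maximum principle then turns this into convergence in $L^1(\Omega)$.

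Several other known ideas enter the proof. Repeated integration by parts in an iterated equation was used for SDEs by Davie \cite{davie}. Freezing the drift over a short time interval comes from \cite{DF}, and our dyadic version of it is close to \cite{le}. The last step combines the test functions of Yamada and Watanabe \cite{YW} with the idea of looking at the maximum of two solutions, which is classical for scalar SDEs \cite{legall}.

The second goal is to determine for which $\alpha$ the noise regularizes all bounded measurable drifts. This is true for $\alpha>1$, since $\beta_c<0$, and we prove that it is false for $\alpha<1$. So the threshold is the same as for scalar SDEs, in any dimension. We do not decide the case $\alpha=1$.

Section \ref{sec-main} treats existence and uniqueness, and Section \ref{sec-bdd} treats bounded drifts. The appendices contain the deterministic facts that we need. We denote by $C_b^\infty$ the set of smooth functions which are bounded together with all their derivatives.

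\section{Existence and uniqueness of solution}
\label{sec-main}

In this section, we work under the following assumption.

\medskip

{\bf Assumption A.} We have $1<\alpha\leq2$ and $\alpha<1+2/d$. The map $z\mapsto\langle b(z,\cdot),f\rangle$ is Borel for every Schwartz function $f$, and there exists $\beta\in(\beta_c,0)$ such that
\[
K:=1+\sup_z\|b(z,\cdot)\|_{\cC^\beta}<\infty.
\]

\begin{remark}
{\rm
{\em (i)} The formal analogue of the condition $\beta>-1$ of \cite{ABLM} is $\beta>1-1/(2H)$. It would cover bounded drifts only for $\alpha>(d+2)/(d+1)$.

{\em (ii)} Finite measures belong to $\cC^{-1}$. Hence a Dirac mass is an allowed drift if $H<1/3$, that is, if $\alpha>3(d+2)/(3d+2)$.

{\em (iii)} We do not claim that $\beta_c$ is optimal.
}
\end{remark}

We fix $\gamma\in(\beta_c,\beta)$ with $\beta-\gamma\leq1$. Then $\delta:=(1-H+2H\gamma)/2>0$, and
\begin{equation}
\label{delta}
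\kappa+H(\gamma-1)=\delta,\qquad 1+H\gamma=\kappa+\delta.
\end{equation}
Next, we fix $\e\in(0,H)$ so small that the numbers $\oH=H+\e$ and $\lambda=-\oH\gamma>0$ satisfy
\begin{equation}
\label{Hbar}
\oH+2\lambda<1,\qquad \kappa+\oH(\gamma-1)>0.
\end{equation}
The constants $C$ may change from line to line. They depend only on $\alpha,d,c_+\vee c_-,\beta,\gamma$ and $\e$, unless we state otherwise. The only property of the predictable field $V$ that we will use is that
\begin{equation}
\label{V}
V(t,x)-Z^s(t,x)\ \mbox{ is $\cF_s$-measurable for all $0\leq s\leq t$}.
\end{equation}

We measure distances in $\bR^{1+d}$ by $\|z\|=\max(|t|^{1/2},|x|_\infty)$. Let $B(z,\rho)$ be the open ball for this metric, and let $B^+(z,\rho)=\{z'\in B(z,\rho);\,t'\geq t\}$.

\medskip

Our first task is to study the joint law of the stochastic convolution at distinct points $z_1,\ldots,z_n$. We introduce the vector
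\[
\vg(z)=\big(g(z_1-z),\ldots,g(z_n-z)\big)\in\bR^n.
\]
Let $q:\bR^{1+d}\to[0,1]$ be a Borel function which vanishes for $t<0$, and let $\mu_q$ be the law of $\int q^{1/\alpha}\vg\,dL$. Since $L$ is strictly stable, the Fourier transform of $\mu_q$ is $\vc\mapsto\exp\{-\int q(z)\Psi(\vc\cdot\vg(z))dz\}$, where $\Psi$ is the characteristic exponent of $L$. Hence $\mu_{q+q'}=\mu_q*\mu_{q'}$. For $\vv\in\bR^n$, we write $\partial_{\vv}=\vv\cdot\nabla$ and
\[
\cN_q(\vv)=\sup\Big\{\Big|\int\partial_{\vv}F\,d\mu_q\Big|;\ F\in C_b^\infty(\bR^n),\ \|F\|_\infty\leq1\Big\}.
\]
The operator $F\mapsto\int\partial_\vv F(\cdot+\vr)\mu_q(d\vr)$ has norm at most $\cN_q(\vv)$ for the supremum norm. By composing such operators, we see that
\begin{equation}
\label{product}
\Big|\int\partial_{\vv_1}\cdots\partial_{\vv_N}F\,d\mu_q\Big|\leq\|F\|_\infty\prod_{i=1}^N\cN_{q_i}(\vv_i)\qquad\mbox{if } q_1+\cdots+q_N\leq q.
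\end{equation}
In particular, $\cN_q$ is non-increasing in $q$. The point of the next lemma is that its constant depends neither on $n$ nor on the position of the points outside the ball.

\begin{lemma}
\label{lem-ibp}
Let $p\in(0,1]$ and $\rho>0$.

a) If $q\geq p1_{B^+(z,\rho)}$, and $\|z_j-z\|>\rho$ for all $j$ with $t_j>t$, then
\[
\cN_q(\vg(z))\leq C(p\rho^{d+2})^{-1/\alpha}.
\]

b) If $q\geq p1_{B(z_j,\rho)}$, and $\|z_i-z_j\|>\rho$ for all $i\neq j$, then the $j$-th coordinate vector $\ve_j$ satisfies
\[
\cN_q(\ve_j)\leq Cp^{-1/\alpha}\rho^{-2H}.
\]
\end{lemma}

\begin{proof}
a) Let $Q=B^+(z,\rho)$. We may assume that $q=p1_Q$. For $\vc\in\bR^n$, the function $\vc\cdot\vg$ coincides on $Q$ with $\sum_{t_j>t}c_jg(z_j-\cdot)$, which is a smooth solution of $\partial_t\Theta+\frac12\Delta\Theta=0$ near the closure of $Q$. By Lemma \ref{lem-sample} and scaling, there exist disjoint sets $W_k\subset Q$ and numbers $a_k>0$ such that
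\begin{equation}
\label{sample}
|\vc\cdot\vg(z)|\leq\sum_ka_k|\vc\cdot\vg(\zeta_k)|\quad\mbox{for all $\vc\in\bR^n$ and all choices of $\zeta_k\in W_k$},
\end{equation}
and $\sum_ka_k|W_k|^{-1/\alpha}\leq C\rho^{-(d+2)/\alpha}$. Let $Y$ have law $\mu_q$, and let $F\in C_b^\infty$ with $|F|\leq1$.

\medskip

{\em Case 1. $\alpha<2$.} By symmetry, we may assume that $c_+\geq c_-$. We realize $Y$ as the compensated integral of $\xi\vg(\zeta)$ with respect to a Poisson random measure on $Q\times\bR$ of intensity $p\,d\zeta\,\nu(d\xi)$. On the cell $W_k$, we take as truncation level the size $h_k$ of the second largest positive jump in this cell. There is exactly one atom $(\zeta_k,\xi_k)$ with $\zeta_k\in W_k$ and $\xi_k>h_k$.

The map $\xi\mapsto pc_+|W_k|\xi^{-\alpha}/\alpha$ sends the positive jump sizes in $W_k$ to the arrival times $\Gamma_1<\Gamma_2<\cdots$ of a unit Poisson process, and the locations are independent of the sizes. Given $(\Gamma_i)_{i\geq2}$, the variable $\Gamma_1$ is uniform on $(0,\Gamma_2)$. Let $\cG_k$ be the $\sigma$-field generated by $\zeta_k$ and by all atoms other than $(\zeta_k,\xi_k)$. It follows that given $\cG_k$, the variable $\xi_k$ has density $\alpha h_k^\alpha\xi^{-\alpha-1}$ on $(h_k,\infty)$, and that
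\[
\bE[h_k^{-1}]=C(p|W_k|)^{-1/\alpha}.
\]
The vector $Y_k=Y-\xi_k\vg(\zeta_k)$ is $\cG_k$-measurable. Integrating by parts, we obtain
\[
\big|\bE[\vg(\zeta_k)\cdot\nabla F(Y)\,|\,\cG_k]\big|
=\Big|\int_{h_k}^\infty\frac{d}{d\xi}F\big(Y_k+\xi\vg(\zeta_k)\big)\,\frac{\alpha h_k^\alpha}{\xi^{\alpha+1}}\,d\xi\Big|\leq\frac{2\alpha}{h_k}.
\]
The $\sigma$-field $\cG=\sigma(\zeta_1,\zeta_2,\ldots)$ is contained in every $\cG_k$. We apply \eqref{sample} to $\vc=\bE[\nabla F(Y)|\cG]$ and take expectations:
\[
|\bE[\partial_{\vg(z)}F(Y)]|\leq\sum_ka_k\bE|\vc\cdot\vg(\zeta_k)|\leq2\alpha\sum_ka_k\bE[h_k^{-1}]\leq C(p\rho^{d+2})^{-1/\alpha}.
\]

{\em Case 2. $\alpha=2$.} Let $\vc=\bE[\nabla F(Y)]$ and $\varsigma^2=\bE|\vc\cdot Y|^2=p\int_Q(\vc\cdot\vg)^2$. By Gaussian integration by parts, $\varsigma^2=\bE[F(Y)\,\vc\cdot Y]\leq\varsigma$, and so $\varsigma\leq1$. We average \eqref{sample} over $\zeta_k\in W_k$ and use the Cauchy-Schwarz inequality. This gives $|\vc\cdot\vg(z)|\leq\sum_ka_k(p|W_k|)^{-1/2}$, as required.

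\medskip

b) Let $\chi$ be a parabolically rescaled smooth cutoff function, equal to $1$ on $B(z_j,\rho/4)$ and supported in $B(z_j,\rho/2)$. Then $f=(\partial_t-\frac12\Delta)\chi$ satisfies $\int|f|\leq C\rho^d$, and
\[
\int f(z)\vg(z)dz=(\chi(z_1),\ldots,\chi(z_n))=\ve_j.
\]
If $f(z)\neq0$, then part a) applies at $z$ with radius $\rho/5$. Therefore,
\[
\cN_q(\ve_j)\leq\int|f(z)|\,\cN_q(\vg(z))dz\leq Cp^{-1/\alpha}\rho^{d-(d+2)/\alpha}=Cp^{-1/\alpha}\rho^{-2H}.\qedhere
\]
\end{proof}

From now on, $m$ is a fixed integer larger than $1-\gamma$. As a first application, let $\theta\in\{\gamma,\gamma-1\}$, $f\in C_b^\infty(\bR)$ and $0<\tau\leq t\wedge1$. Then
\begin{equation}
\label{one-point}
\sup_{r\in\bR}\big|\bE f\big(r+Z^{t-\tau}(t,x)\big)\big|\leq C\tau^{H\theta}\|f\|_{\cC^\theta}.
\end{equation}
To see this, we decompose $f$ as in \eqref{decomp} with $\eta=\tau^H$. Then we use \eqref{product} and Lemma \ref{lem-ibp}.b) with $n=1$ and $q_1=\cdots=q_m=m^{-1}1_{B((t,x),\sqrt\tau)}$.

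We need a version of \eqref{one-point} for many points. Let
\[
\omega(\ell)=\ell^{-d-2H}\max(\ell,1/\ell)^{2\e},\qquad \ell>0.
\]
Since $\e<H$, this function is decreasing, and
\begin{equation}
\label{int-omega}
\int_{\bR^d}\omega(\|(t,x)\|)dx\leq Ct^{-\oH}\qquad\mbox{for }0<t\leq1.
\end{equation}
Given $s\geq0$ and points $z_1,\ldots,z_n$ with $s<t_n<\cdots<t_1\leq1$, we define
\[
\sigma_j=t_j-s,\qquad \ell_i=\min_{j<i}\|z_j-z_i\|,\qquad \rho_j=\sqrt{\sigma_j}\wedge\min_{i\leq n,\,i\neq j}\|z_i-z_j\|,
\]
where all indices are at least $1$, and
\begin{equation}
\label{def-Pi}
\Pi_n=\prod_{i=2}^n\omega(\ell_i)\prod_{j=1}^n\rho_j^{-2\lambda}.
\end{equation}
We add one more point $z_{n+1}=(s,y)$, and we let $\ell_{n+1}=\min_{j\leq n}\|z_j-z_{n+1}\|$. The vector $\vg$ now has $n+1$ coordinates.

\begin{lemma}
\label{lem-many}
Let $n\geq1$, $0<\tau\leq s\wedge\sigma_n$, $\theta\in\{\gamma,\gamma-1\}$ and $f_1,\ldots,f_{n+1}\in C_b^\infty(\bR)$. For $\vr\in\bR^{n+1}$, let
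\[
F(\vr)=\partial_{\vg(z_2)}\cdots\partial_{\vg(z_{n+1})}\prod_{j=1}^{n+1}f_j(r_j),\qquad
\Phi(\vr)=\bE F\big(\vr+(Z^{s-\tau}(z_j))_{j\leq n+1}\big).
\]
Then for all $\vr$ and all $y'\in\bR^d$,
\[
|\Phi(\vr)|\leq D\qquad\mbox{and}\qquad|\partial_{\vg(s,y')}\Phi(\vr)|\leq D\sum_{j=1}^n\omega(\|z_j-(s,y')\|),
\]
where $D=C^n\,\Pi_n\,\omega(\ell_{n+1})\,\tau^{\oH\theta}\|f_{n+1}\|_{\cC^\theta}\prod_{j=1}^n\|f_j\|_{\cC^\gamma}$.
\end{lemma}

\begin{proof}
We use \eqref{product} with $q=1_{\{t>s-\tau\}}$, giving each derivative its own part of the noise. For $k\in\bZ$, let $\pi_k=c2^{-2\alpha\e|k|}$, where $c$ is chosen so that $\sum_k\pi_k=1/(m+2)$.

\medskip

\underline{The directions $\vg(z_i)$.} For $2\leq i\leq n+1$, let $k(i)\in\bZ$ be such that $\ell_i/4<2^{k(i)}\leq\ell_i/2$, and let $q_i=\pi_{k(i)}1_{B^+(z_i,2^{k(i)})}$. By Lemma \ref{lem-ibp}.a),
\[
\cN_{q_i}(\vg(z_i))\leq C\omega(\ell_i).
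\]
If $j<i$ and $k(j)=k(i)$, then $\|z_i-z_j\|\geq\ell_i\geq2^{k(i)+1}$, so the two balls are disjoint. Hence $\sum_iq_i\leq q/(m+2)$.

\medskip

\underline{The directions $\ve_j$.} Let $\rho_{n+1}=\sqrt\tau$. For every $j\leq n+1$, the ball $B(z_j,\rho_j)$ lies in $\{t>s-\tau\}$ and contains none of the other $n$ points. Let $k'(j)\in\bZ$ be such that $\rho_j/4<2^{k'(j)}\leq\rho_j/2$, and let $q_j'=\pi_{k'(j)}1_{B(z_j,2^{k'(j)})}$. As above, $\sum_jq'_j\leq q/(m+2)$. Since $\rho_j\leq1$, Lemma \ref{lem-ibp}.b) gives
\[
\cN_{q'_j}(\ve_j)\leq C\rho_j^{-2\oH}.
\]

\underline{The direction $\vg(s,y')$.} Let $q''=q/(m+2)$. We use Lemma \ref{lem-ibp}.a) with radius $\frac12\min_{j\leq n}\|z_j-(s,y')\|$, and we get
\[
\cN_{q''}(\vg(s,y'))\leq C\sum_{j=1}^n\omega(\|z_j-(s,y')\|).
\]

We now write $f_j=f_{j,0}+f_{j,1}^{(m)}$ as in \eqref{decomp}, with $\eta=\eta_j=\rho_j^{2\oH}$, and we expand the product into $2^{n+1}$ terms. Since $\sum_iq_i+m\sum_jq'_j+q''\leq q$, inequality \eqref{product} applies to each term. The $m$ derivatives of $f_{j,1}$ cost $C\eta_j^{-m}$. So in every term, the $j$-th factor contributes at most $C\eta_j^{\gamma}\|f_j\|_{\cC^\gamma}=C\rho_j^{-2\lambda}\|f_j\|_{\cC^\gamma}$ if $j\leq n$, and $C\tau^{\oH\theta}\|f_{n+1}\|_{\cC^\theta}$ if $j=n+1$.
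\end{proof}

Next, we describe the perturbations of the drift which we will encounter. A Borel function $G(z,a,r)$ of $z\in\bR_+\times\bR^d$, $a\in\bR^3$ and $r\in\bR$ is called {\em admissible} if it is smooth in $(a,r)$, and if $G$ and each of its derivatives in $(a,r)$ are bounded. For such a function, and for a predictable $\bR^3$-valued field $X$, we set
\[
\tn G=\sup_{z,a}\big(\|G(z,a,\cdot)\|_{\cC^\gamma}+\|\nabla_aG(z,a,\cdot)\|_{\cC^{\gamma-1}}\big),\qquad G_X(z)=G(z,X(z),V(z)).
\]
A scalar field $\varphi$ is identified with $(\varphi,0,0)$. For example, $b_k(V+\varphi)=G^k_\varphi$, where $G^k(z,a,r)=b_k(z,a_1+r)$ is admissible and $\tn{G^k}\leq CK$.

\begin{lemma}
\label{lem-apriori}
Let $G$ be admissible and $[X]_T<\infty$.

a) Let $0\leq s_0<s\leq T$ with $s-s_0\leq1$. Let $(A_t)_{t\in[s_0,s]}$ be an adapted process such that $\|A_t-A_{t'}\|_2\leq N|t-t'|^\kappa$. Then for all $y\in\bR^d$,
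\[
|\bE[A_sG_X(s,y)]|\leq C\tn G(1+[X]_T)\big(\|A_{s_0}\|_2+N(s-s_0)^\kappa\big)(s-s_0)^{H\gamma}.
\]

b) If $T\leq1$, then $[g\star G_X]_T\leq CT^\delta\tn G(1+[X]_T)$.
\end{lemma}

\begin{proof}
a) Let $\zeta=(s,y)$, $\tau_i=2^{-i}(s-s_0)$ and $X_i=P_{\tau_i}X(s-\tau_i,\cdot)(y)$. Then $X_i$ is $\cF_{s-\tau_i}$-measurable and $\|X_i-X(\zeta)\|_2\leq[X]_T\tau_i^\kappa$. Hence
\[
R_i:=\bE[A_{s-\tau_i}G(\zeta,X_i,V(\zeta))]\longrightarrow\bE[A_sG_X(\zeta)].
\]
We condition on $\cF_{s_0}$ in $R_0$, and on $\cF_{s-\tau_{i+1}}$ in $R_{i+1}-R_i$. By \eqref{V}, we can then apply \eqref{one-point} to $G(\zeta,a,\cdot)$ and $\nabla_aG(\zeta,a,\cdot)$. This gives $|R_0|\leq C\tn G\|A_{s_0}\|_2\tau_0^{H\gamma}$ and
\[
|R_{i+1}-R_i|\leq C\tn G\Big(N\tau_i^{\kappa+H\gamma}+\big(\|A_{s_0}\|_2+N\tau_0^\kappa\big)[X]_T\tau_i^{\kappa+H(\gamma-1)}\Big).
\]
By \eqref{delta}, both exponents of $\tau_i$ are positive. We sum over $i$ and use $\tau_0^\delta\leq1\leq\tau_0^{H\gamma}$.

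b) Since $G$ is bounded, $N=[g\star G_X]_T$ is finite. We fix $s_0<t\leq T$ and $x$, and we let
\[
A_s=\int_{s_0}^s\int_{\bR^d}g(t-s',x-y)G_X(s',y)dyds',\qquad s\in[s_0,t].
\]
By the semigroup property and Minkowski's inequality, $\|A_s-A_{s'}\|_2\leq N|s-s'|^\kappa$. Part a) and \eqref{delta} give
\begin{align*}
\bE[A_t^2]&=2\int_{s_0}^t\int_{\bR^d}g(t-s,x-y)\bE[A_sG_X(s,y)]dyds\\
&\leq C\tn G(1+[X]_T)N(t-s_0)^{2\kappa+\delta}.
\end{align*}
The variable $A_t$ is the increment which appears in the definition of $N$. Therefore $N^2\leq CT^\delta\tn G(1+[X]_T)N$.
\end{proof}

The function $b_k$ is bounded and Lipschitz in $r$. So for any bounded predictable field $f$, the equation $\varphi=g\star(b_k(V+\varphi)+f)$ has a unique solution, which is obtained path by path from Picard's iterations. When $f=0$, we denote it by $\varphi_k$, and we let $u_k=V+\varphi_k$. The following theorem is the main estimate of this article.

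\begin{theorem}
\label{th-mean}
There exists $T_0\in(0,1]$, which depends on $K$ but not on $k$ or $V$, such that $[\varphi_k]_{T_0}\leq1$ and the following holds. Let $G$ be admissible with $\tn G\leq1$, let $[X]_{T_0}\leq M$, and let $v$ be the solution of
\[
v=V+g\star\big(b_k(v)+G_X\big).
\]
Then $|\bE[v(z_0)-u_k(z_0)]|\leq C_{K,M}\tn G$ for all $z_0\in[0,T_0]\times\bR^d$.
\end{theorem}

\begin{proof}
Let $T\leq1$, $t_0\leq T$ and $\varphi=v-V$.

\medskip

{\em Step 1. Bounds on increments.} We have $[\varphi]_T<\infty$, and by Lemma \ref{lem-apriori}.b),
\[
[\varphi]_T\leq CKT^\delta(1+[\varphi]_T)+C\tn G(1+M).
\]
We take $T$ so small that $CKT^\delta\leq1/2$. Then $[\varphi]_T\leq1+C\tn G(1+M)$. The case $G=0$ gives $[\varphi_k]_T\leq1$.

\medskip

{\em Step 2. Iteration of the equation.} Let $S_n$ be the set of $(z_1,\ldots,z_n)$ such that $0<t_n<\cdots<t_1<t_0$. For such points, we define
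\[
B_n(\vr)=\partial_{\vg(z_2)}\cdots\partial_{\vg(z_n)}\prod_{j=1}^nb_k(z_j,r_j),\qquad\vr\in\bR^n.
\]
The $j$-th coordinate of $\vg(z_i)$ vanishes for $j\geq i$. Hence
\begin{equation}
\label{rec}
B_{n+1}(\vr,r_{n+1})=b_k(z_{n+1},r_{n+1})\,\partial_{\vg(z_{n+1})}B_n(\vr).
\end{equation}
Moreover, $|B_n|\leq C_{n,k}\prod_{i=2}^n\sum_{1\leq j<i}g(z_j-z_i)$, and the same bound holds for $\nabla B_n$. So all the integrals in this step converge absolutely.

Let $f=b_k(v)+G_X$, and let $v^s=V+g\star(f1_{\{t<s\}})$ be the field whose drift is switched off at time $s$. Note that $v^s(t,x)=v(t,x)$ if $t\leq s$. The vector $\vv^s=(v^s(z_j))_{j\leq n}$ is Lipschitz in $s$, with derivative $\int f(s,y)\vg(s,y)dy$. By the ordinary chain rule,
\begin{equation}
\label{chain}
B_n(\vv^{t_n})=B_n(\vv^0)+\int_0^{t_n}\int_{\bR^d}f(s,y)\,\partial_{\vg(s,y)}B_n(\vv^s)\,dyds.
\end{equation}
We define
\[
I_n=\int_{S_n}g(z_0-z_1)\bE[B_n(\vv^{t_n})]d{\bf z},\qquad I_n^0=\int_{S_n}g(z_0-z_1)\bE[B_n(\vv^0)]d{\bf z}.
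\]
For any admissible $G'$ and any field $X'$, we also define
\[
\cR_n(G',X')=\int_{S_{n+1}}g(z_0-z_1)\,\bE\big[G'_{X'}(z_{n+1})\,\partial_{\vg(z_{n+1})}B_n(\vv^{t_{n+1}})\big]d{\bf z}.
\]
By \eqref{rec}, $I_{n+1}=\cR_n(G^k,\varphi)$. So \eqref{chain} gives $I_n=I_n^0+\cR_n(G,X)+I_{n+1}$. Since $I_1=\bE[(g\star b_k(v))(z_0)]$, we obtain for every $N\geq1$
\begin{equation}
\label{series}
\bE[\varphi(z_0)]=\sum_{n=1}^NI_n^0+\bE[(g\star G_X)(z_0)]+\sum_{n=1}^N\cR_n(G,X)+\cR_N(G^k,\varphi).
\end{equation}

{\em Step 3. Estimate of $\cR_n$.} We claim that
\begin{equation}
\label{Rn}
|\cR_n(G',X')|\leq M'\tn{G'}\,(CK)^n\,T^{(n-1)(1-\oH-\lambda)},
\end{equation}
where $M'=1+[X']_T+[\varphi]_T$. We fix a point of $S_{n+1}$ and write $z_{n+1}=(s,y)$. Let ${\bf V}=(V(z_j))_{j\leq n+1}$, and
\[
F_a(\vr)=G'(z_{n+1},a,r_{n+1})\,\partial_{\vg(z_{n+1})}B_n(r_1,\ldots,r_n),\qquad \vm=\int_{\bR^d}\varphi(s,y')\vg(s,y')dy'.
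\]
By the semigroup property, the first $n$ coordinates of ${\bf V}+\vm$ form the vector $\vv^s$. The last coordinate is $V(z_{n+1})$, since $g(0,\cdot)=0$. So the expectation in the definition of $\cR_n$ is
\[
R=\bE[F_{X'(s,y)}({\bf V}+\vm)].
\]
Let $\tau_i=2^{-i}(s\wedge\sigma_n)$, and
\[
X_i=P_{\tau_i}X'(s-\tau_i,\cdot)(y),\qquad\vm_i=\int_{\bR^d}P_{\tau_i}\varphi(s-\tau_i,\cdot)(y')\,\vg(s,y')dy'.
\]
Since $F_a(\vr)$ is Lipschitz in $(a,\vr)$, the numbers $R_i=\bE[F_{X_i}({\bf V}+\vm_i)]$ converge to $R$.

Let ${\bf Z}_i=(Z^{s-\tau_i}(z_j))_{j\leq n+1}$ and $\Phi_i(a,\vr)=\bE F_a(\vr+{\bf Z}_i)$. The vector ${\bf Z}_i$ is independent of $\cF_{s-\tau_i}$, while ${\bf U}_i={\bf V}-{\bf Z}_i$ is $\cF_{s-\tau_i}$-measurable by \eqref{V}. Hence $R_0=\bE\Phi_0(X_0,{\bf U}_0+\vm_0)$, and
\[
R_{i}-R_{i-1}=\bE\big[\Phi_{i}(X_{i},{\bf U}_{i}+\vm_{i})-\Phi_{i}(X_{i-1},{\bf U}_{i}+\vm_{i-1})\big],\qquad i\geq1.
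\]
Lemma \ref{lem-many} applies to $F_a$ with $\theta=\gamma$, and to $\nabla_aF_a$ with $\theta=\gamma-1$. Let $D'=(CK)^n\tn{G'}\Pi_n\omega(\ell_{n+1})$. Using also \eqref{int-omega} and $\sigma_j\geq\tau_i$, we obtain
\[
|\Phi_0|\leq D'\tau_0^{-\lambda},\qquad|\nabla_a\Phi_i|\leq D'\tau_i^{\oH(\gamma-1)},
\]
\[
\int_{\bR^d}\sup_{a,\vr}|\partial_{\vg(s,y')}\Phi_i(a,\vr)|\,dy'\leq CnD'\tau_i^{\oH(\gamma-1)}.
\]
Now $\bE|X_i-X_{i-1}|\leq CM'\tau_i^\kappa$, and $\vm_i-\vm_{i-1}=\int\phi_i(y')\vg(s,y')dy'$ for a field $\phi_i$ with $\bE|\phi_i(y')|\leq CM'\tau_i^\kappa$. By the mean value theorem,
\[
|R_i-R_{i-1}|\leq CnM'D'\tau_i^{\kappa+\oH(\gamma-1)}.
\]
This is summable by \eqref{Hbar}. Therefore,
\[
|R|\leq CnM'D'\tau_0^{-\lambda}\leq CnM'D's^{-\lambda}\sigma_n^{-\lambda}.
\]

It remains to integrate over $S_{n+1}$. The only factor which depends on $y$ is $\omega(\ell_{n+1})$, and by \eqref{int-omega} its integral is at most $Cn\sigma_n^{-\oH}$. We absorb the powers of $n$ in $C^n$, and we get
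\[
|\cR_n(G',X')|\leq M'\tn{G'}(CK)^n\int_0^{t_0}s^{-\lambda}\int_{S_n\cap\{t_n>s\}}g(z_0-z_1)\,\sigma_n^{-\oH-\lambda}\,\Pi_n\,d{\bf z}\,ds.
\]
Since $\lambda<1$, relation \eqref{Rn} follows from Lemma \ref{lem-tree}.

\medskip

{\em Step 4. Conclusion.} We choose $T=T_0$ as in Step 1, and such that $CKT_0^{1-\oH-\lambda}\leq1/2$ in \eqref{Rn}. Identity \eqref{series} also holds for $\varphi_k$, with $G=0$. The terms $I_n^0$ are the same in both identities, since they involve only $V$ and $b_k$. We subtract the two identities and let $N\to\infty$. By \eqref{Rn} and Step 1, both remainders tend to $0$, and
\[
\bE[\varphi(z_0)-\varphi_k(z_0)]=\bE[(g\star G_X)(z_0)]+\sum_{n\geq1}\cR_n(G,X).
\]
We conclude by Lemma \ref{lem-apriori}.b) and \eqref{Rn}.
\end{proof}

We now pass from means to absolute values. This is where we use the fact that the equation is scalar.

\begin{lemma}
\label{lem-L1}
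For every $M>0$, there exists a sequence $\epsilon_k\to0$ with the following property. Let $u=V+\varphi$ with $[\varphi]_{T_0}\leq M$, and let $\varphi^{(l)}=g\star b_l(u)$. Then for all $l\geq k$ and $z\in[0,T_0]\times\bR^d$,
\[
\bE|\varphi^{(l)}(z)-\varphi_k(z)|\leq\epsilon_k+C_k\big(g\star\bE|\varphi-\varphi^{(l)}|\big)(z),
\]
where $C_k$ depends only on the Lipschitz constant of $b_k$.
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$. Since $1/a$ is not integrable at $0$, there exists a smooth probability density with compact support in $(0,\eta)$ which is bounded by $\eta/a$. Let $\vartheta$ be the function which vanishes on $(-\infty,0]$ and whose second derivative is this density. Then
\[
0\leq\vartheta'\leq1,\qquad 0\leq|a|\vartheta''(a)\leq\eta,\qquad a_+-\eta\leq\vartheta(a)\leq a_+.
\]
Let $\psi=\varphi^{(l)}-\varphi_k$. Then $\psi=g\star f$ for the bounded field $f=b_l(u)-b_k(u_k)$, and
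\begin{equation}
\label{kato}
\vartheta(\psi)=g\star\Big(\vartheta'(\psi)f-\frac12\vartheta''(\psi)|\nabla_x\psi|^2\Big).
\end{equation}
For smooth $f$, this is the chain rule. The general case follows by mollifying $f$, since $\psi$ and $\nabla_x\psi$ then converge pointwise and boundedly.

The field $w=u_k+\vartheta(\psi)$ is a smoothed maximum of $u_k$ and $V+\varphi^{(l)}$. By \eqref{kato},
\[
w=V+g\star\Big(b_k(w)+G_X+E-\frac12\vartheta''(\psi)|\nabla_x\psi|^2\Big).
\]
Here $E=\vartheta'(\psi)\big(b_k(V+\varphi)-b_k(V+\varphi^{(l)})\big)$, $X=(\varphi_k,\psi,\varphi)$, and $G=G_1+G_2$, with
\begin{align*}
G_1(z,a,r)&=(1-\vartheta'(a_2))\big\{b_k(z,r+a_1)-b_k(z,r+a_1+\vartheta(a_2))\big\}\\
&\quad+\vartheta'(a_2)\big\{b_k(z,r+a_1+a_2)-b_k(z,r+a_1+\vartheta(a_2))\big\},\\
G_2(z,a,r)&=\vartheta'(a_2)(b_l-b_k)(z,r+a_3).
\end{align*}
By Lemma \ref{lem-apriori}.b), $[X]_{T_0}\leq C_{K,M}$.

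We estimate $\tn G$ using \eqref{besov}. In each line of $G_1$, the two arguments of $b_k$ differ by at most $\eta$ whenever the factor in front is not zero. Hence
\[
\|G_1\|_{\cC^\gamma}+\|\partial_{a_1}G_1\|_{\cC^{\gamma-1}}\leq CK\eta^{\beta-\gamma}.
\]
Writing $b_k'=\partial_rb_k$, we have
\begin{align*}
\partial_{a_2}G_1&=\vartheta''(a_2)\big\{b_k(z,r+a_1+a_2)-b_k(z,r+a_1)\big\}\\
&\quad+\vartheta'(a_2)\big\{b'_k(z,r+a_1+a_2)-b'_k(z,r+a_1+\vartheta(a_2))\big\}.
\end{align*}
In $\cC^{\gamma-1}$, the first line has norm at most $CK|a_2|\vartheta''(a_2)\leq CK\eta$, and the second line has norm at most $CK\eta^{\beta-\gamma}$. For $G_2$ we use \eqref{mollify}. Altogether,
\begin{equation}
\label{Gsmall}
\tn G\leq CK\Big(\eta^{\beta-\gamma}+(1+\|\vartheta''\|_\infty)k^{-(\beta-\gamma)/2}\Big).
\end{equation}
We take $\eta=\eta_k\to0$ so slowly that the right-hand side, which we call $\epsilon_k'$, tends to $0$.

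Let $v$ be as in Theorem \ref{th-mean}, and let $\Lambda_k$ be the Lipschitz constant of $b_k$. The bounded field $w-v$ starts from $0$ and solves a linear heat equation. The potential of this equation is bounded by $\Lambda_k$, and its source is at most $|E|\leq\Lambda_k|\varphi-\varphi^{(l)}|$. By the Feynman-Kac formula,
\[
w-v\leq\Lambda_ke^{\Lambda_k}\,g\star|\varphi-\varphi^{(l)}|.
\]
Since $\psi_+\leq\eta_k+(v-u_k)+(w-v)$, Theorem \ref{th-mean} gives
\[
\bE[\psi_+(z)]\leq\eta_k+C_{K,M}\epsilon'_k+\Lambda_ke^{\Lambda_k}\big(g\star\bE|\varphi-\varphi^{(l)}|\big)(z),
\]
as soon as $\epsilon_k'\leq1$. For the finitely many other values of $k$, we use $\|\psi(z)\|_2\leq C_{K,M}$. The bound for $\psi_-$ follows by changing the signs of $L$, $V$ and $u$, and replacing $b(z,r)$ by $-b(z,-r)$.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{th-main}
Under Assumption A, equation \eqref{heat} has a strong solution. If $u$ and $\tilde u$ are two solutions with the same noise, filtration and initial condition, then $u(z)=\tilde u(z)$ a.s., for every $z$.
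\end{theorem}

\begin{proof}
\underline{Uniqueness on $[0,T_0]$.} Let $u=V+\varphi$ be a solution. By Lemma \ref{lem-apriori}.b), the variables $\varphi^{(l)}(z)$ are bounded in $L^2(\Omega)$, uniformly in $l$ and $z\in[0,T_0]\times\bR^d$. By \eqref{def-sol}, $\bE|\varphi^{(l)}-\varphi|$ therefore tends to $0$ pointwise and boundedly. Letting $l\to\infty$ in Lemma \ref{lem-L1}, we obtain $\bE|\varphi(z)-\varphi_k(z)|\leq\epsilon_k$. So every solution is the limit of the same sequence $(u_k)_k$.

\medskip

\underline{Existence on $[0,T_0]$.} We apply Lemma \ref{lem-L1} to $u=u_l$, with $M=1$. In this case $\varphi^{(l)}=\varphi=\varphi_l$, and hence
\[
\sup_{z\in[0,T_0]\times\bR^d}\bE|\varphi_l(z)-\varphi_k(z)|\leq\epsilon_k\qquad\mbox{for all } l\geq k.
\]
We choose a subsequence along which $\sum\epsilon_k<\infty$. Let $\varphi$ be the pointwise limit of $\varphi_k$ along this subsequence where it exists, and $0$ elsewhere. Then $\varphi$ is predictable, and $\varphi_k(z)\to\varphi(z)$ in $L^1(\Omega)$, uniformly in $z$. By Fatou's lemma, $[\varphi]_{T_0}\leq1$.

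Let $u=V+\varphi$. Since $b_l$ is Lipschitz,
\[
(g\star b_l(u))(z)-\varphi(z)=\lim_{k\to\infty}\big(g\star(b_l-b_k)(u_k)\big)(z)\quad\mbox{in } L^1(\Omega).
\]
By Lemma \ref{lem-apriori}.b) and \eqref{mollify}, the $L^2(\Omega)$-norm of this limit is at most $CKl^{-(\beta-\gamma)/2}$. So $u$ is a solution on $[0,T_0]$. It is strong, because each $u_k$ is adapted to the filtration of the noise.

\medskip

\underline{Extension to all times.} Suppose that the theorem is proved on $[0,T]$, and that $\bE|\varphi^{(l)}-\varphi|\to0$ uniformly on $[0,T]\times\bR^d$. We have just proved this for $T=T_0$. For any extension of $\varphi$ beyond time $T$, we set
\begin{align*}
V'(t,x)&=V(T+t,x)+P_t\varphi(T,\cdot)(x),\\
\varphi'(t,x)&=\varphi(T+t,x)-P_t\varphi(T,\cdot)(x).
\end{align*}
The field $V'$ satisfies \eqref{V} for the shifted noise and filtration. The contribution of the time interval $[0,T]$ to $\varphi^{(l)}(T+t,x)$ is $P_t\varphi^{(l)}(T,\cdot)(x)$, which converges to $P_t\varphi(T,\cdot)(x)$ in $L^1(\Omega)$. By the triangle inequality, $[\varphi]_{T+T_0}<\infty$ if and only if $[\varphi']_{T_0}<\infty$. So $V+\varphi$ is a solution on $[0,T+T_0]$ if and only if $V'+\varphi'$ is a solution of the shifted equation on $[0,T_0]$. Since $T_0$ does not depend on $V'$, the first two parts of the proof apply, and we conclude by induction.
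\end{proof}

\begin{remark}
{\rm The Gaussian mollifier plays no special role in \eqref{def-sol}. Let $(\tilde b_k)_k$ be Borel drifts which are in $C_b^\infty$ uniformly in $z$, such that $\sup_z\|(\tilde b_k-b)(z,\cdot)\|_{\cC^\theta}\to0$ for all $\theta<\beta$. Lemma \ref{lem-apriori}.b), applied on successive time intervals, shows that $g\star\tilde b_k(u)$ has the same limit as $g\star b_k(u)$.}
\end{remark}

\section{Bounded measurable drift}
\label{sec-bdd}

In this section, $b$ is a bounded Borel function on $\bR_+\times\bR^d\times\bR$. A {\bf mild solution} of \eqref{heat} is a predictable field $u$ such that for every $z$,
\begin{equation}
\label{mild}
u(z)=V(z)+\int_{\bR_+\times\bR^d}g(z-z')\,b(z',u(z'))\,dz'\quad\mbox{a.s.}
\end{equation}
No other condition is imposed on $u$.

\subsection{Case $\alpha>1$}

The following result extends the theorem of Gy\"ongy and Pardoux to the stable noise.

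\begin{theorem}
\label{th-bdd}
Let $1<\alpha\leq2$ and $\alpha<1+2/d$. For every bounded Borel function $b$, equation \eqref{heat} has a mild solution. This solution is strong, and it is unique up to modification.
\end{theorem}

\begin{proof}
Assumption A holds for any $\beta\in(\beta_c,0)$. If $u=V+\varphi$ is a mild solution, then $[\varphi]_T\leq\|b\|_\infty T^{1-\kappa}$. By Theorem \ref{th-main}, it is therefore enough to prove that
\begin{equation}
\label{equiv}
(g\star b_k(u))(z)\to(g\star b(u))(z)\quad\mbox{in }L^1(\Omega)
\end{equation}
for any field $u=V+\varphi$ such that $[\varphi]_T<\infty$ for all $T$.

Let $\mu$ be the law of $u(t,x)$, where $t>0$. Lemma \ref{lem-apriori}.a), with $A\equiv1$ and $G(z,a,r)=f(a_1+r)$, shows that $|\int fd\mu|\leq C_{t,\varphi}\|f\|_{\cC^\gamma}$ for all $f\in C_b^\infty$. We apply this to $f*(p_{1/k}-p_{1/l})$ with $\|f\|_\infty\leq1$. By \eqref{mollify}, the densities $\mu*p_{1/k}$ form a Cauchy sequence in $L^1(\bR)$. Hence $\mu$ is absolutely continuous.

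For every $z$, we have $b_k(z,\cdot)\to b(z,\cdot)$ Lebesgue-a.e., and so $b_k(z,u(z))\to b(z,u(z))$ a.s. if $t>0$. Relation \eqref{equiv} follows by dominated convergence.
\end{proof}

\subsection{Case $\alpha<1$}

Now $H>1$, so for small times the noise is weaker than a bounded drift. The following example rests on this scaling, as does the example for SDEs in \cite{TTW}.

\begin{theorem}
Let $0<\alpha<1$, $d\geq1$ and $u_0=0$. Let $a=\alpha(H-1)/2>0$, and
\[
b(t,x,r)=\max\big\{-1,\min\{1,(1+a)r/t\}\big\},\qquad t>0.
\]
Then equation \eqref{heat} has two strong mild solutions with different laws.
\end{theorem}

\begin{proof}
Let $\phi_0(t,x)=t$ and $\phi_{n+1}=g\star b(Z^0+\phi_n)$. The function $b$ is non-decreasing and continuous in $r$, and $|b|\leq1$. Hence $\phi_n$ decreases to a limit $\phi^+$, and $u^+=Z^0+\phi^+$ is a strong mild solution.

Let $D_n=t-\phi_n\geq0$, and let $A(t,x)$ be the event $\{(1+a)|Z^0(t,x)|>at\}$. By scaling and the tail estimate for stable laws, $\bP(A(t,x))\leq C_1t^{\alpha(H-1)}=C_1t^{2a}$. Outside $A(t,x)$, we have $(1+a)(Z^0+\phi_n)/t\geq1-(1+a)D_n/t$. Therefore,
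\[
1-b(Z^0+\phi_n)\leq(1+a)\frac{D_n}{t}+2\cdot1_{A(t,x)}.
\]
Since $D_{n+1}=g\star(1-b(Z^0+\phi_n))$, the functions $d_n(t)=\sup_x\bE[D_n(t,x)]$ satisfy
\[
d_0=0,\qquad d_{n+1}(t)\leq\int_0^t\Big((1+a)\frac{d_n(s)}{s}+2C_1s^{2a}\Big)ds.
\]
By induction, $d_n(t)\leq(2C_1/a)t^{1+2a}$ for all $n$. So $\phi^+(t,x)/t\to1$ in $L^1(\Omega)$ as $t\to0$. Since $H>1$, it follows that $u^+(t,x)/t\to1$ in probability.

Starting from $\phi_0=-t$, the same argument gives a strong mild solution $u^-$ such that $u^-(t,x)/t\to-1$ in probability.
\end{proof}

\appendix

\section{Besov spaces}
\label{app-besov}

Let $(\Delta_j)_{j\geq0}$ be the Littlewood-Paley blocks on $\bR$ associated with an even dyadic partition of unity, $\Delta_0$ being the block of low frequencies. The space $\cC^\theta$ consists of the tempered distributions $f$ such that
\[
\|f\|_{\cC^\theta}=\sup_{j\geq0}2^{j\theta}\|\Delta_jf\|_\infty<\infty.
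\]
This norm is invariant under translations and non-decreasing in $\theta$, and $\|f\|_{\cC^0}\leq C\|f\|_\infty$. The facts below follow from Bernstein's inequalities (Lemma 2.1 of \cite{BCD}). For $\upsilon\in[0,1]$,
\begin{equation}
\label{besov}
\|f'\|_{\cC^{\theta-1}}\leq C\|f\|_{\cC^\theta},\qquad\|f(\cdot+a)-f\|_{\cC^{\theta-\upsilon}}\leq C|a|^\upsilon\|f\|_{\cC^\theta}.
\end{equation}
Averaging over $a$, we obtain
\begin{equation}
\label{mollify}
\|f*p_{1/k}\|_{\cC^\theta}\leq\|f\|_{\cC^\theta},\qquad\|f*p_{1/k}-f\|_{\cC^{\theta-\upsilon}}\leq Ck^{-\upsilon/2}\|f\|_{\cC^\theta}.
\end{equation}
Finally, let $m$ be an integer, $-m<\theta<0$ and $\eta\in(0,1]$. Every $f\in C_b^\infty$ can be written as
\begin{equation}
\label{decomp}
f=f_0+f_1^{(m)},\qquad\|f_0\|_\infty\leq C\eta^\theta\|f\|_{\cC^\theta},\qquad\|f_1\|_\infty\leq C\eta^{\theta+m}\|f\|_{\cC^\theta},
\end{equation}
with $f_0,f_1\in C_b^\infty$. Indeed, we take $f_0=\sum_{2^j\leq1/\eta}\Delta_jf$ and $f_1=\sum_{2^j>1/\eta}\partial^{-m}\Delta_jf$, and we use the bound $\|\partial^{-m}\Delta_jf\|_\infty\leq C2^{-jm}\|\Delta_jf\|_\infty$ for $j\geq1$.

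\section{Two deterministic inequalities}

The first inequality bounds a solution of the backward heat equation by its values at arbitrary points, one in each cell. The argument is adapted from the theory of sampling in Bergman spaces (see \cite{CR}).

\begin{lemma}
\label{lem-sample}
Let $Q=B^+(0,1)$. There exist countably many disjoint Borel sets $W_k\subset Q$, and numbers $0<a_k\leq C|W_k|^2$, with the following property. If $\Theta$ is a smooth solution of $\partial_t\Theta+\frac12\Delta\Theta=0$ near the closure of $Q$, then
\[
|\Theta(0)|\leq\sum_ka_k|\Theta(\zeta_k)|\qquad\mbox{for all choices of }\zeta_k\in W_k.
\]
In particular, $\sum_ka_k|W_k|^{-1/\alpha}<\infty$ for $\alpha\geq1$.
\end{lemma}

\begin{proof}
Let $\varrho(z)=1-\|z\|$, $N=2(d+2)$ and $M=\sup_Q\varrho^N|\Theta|<\infty$. For $z\in Q$, the set $B^+(z,\varrho(z)/2)$ is contained in $Q$, and $|\Theta|\leq2^NM\varrho(z)^{-N}$ on this set. We apply the interior derivative estimates for the heat equation (Section 2.3.3 of \cite{evans}), with time reversed:
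\[
\varrho(z)|\nabla_x\Theta(z)|+\varrho(z)^2|\partial_t\Theta(z)|\leq CM\varrho(z)^{-N}.
\]
Since $Q$ is convex, there exists $c\in(0,1/10)$, depending only on $d$, such that
\begin{equation}
\label{osc}
|\Theta(z)-\Theta(z')|\leq\tfrac12M\varrho(z)^{-N}\quad\mbox{for all $z,z'\in Q$ with $\|z-z'\|\leq5c\varrho(z)$}.
\end{equation}

We choose a maximal family of disjoint balls $B(o_k,c\varrho(o_k))$ with centers $o_k\in Q$. Let $W_k=B^+(o_k,c\varrho(o_k))\subset Q$ and $a_k=2^{N+1}\varrho(o_k)^N$. Then $a_k\leq C|W_k|^2$.

Let $z\in Q$. By maximality, $\|z-o_k\|\leq c(\varrho(z)+\varrho(o_k))$ for some $k$. Since $\varrho$ is $1$-Lipschitz for our metric, it follows that $\varrho(z)/2\leq\varrho(o_k)\leq2\varrho(z)$ and $\|z-\zeta_k\|\leq5c\varrho(z)$. By \eqref{osc},
\[
\varrho(z)^N|\Theta(z)|\leq\tfrac12a_k|\Theta(\zeta_k)|+\tfrac12M.
\]
Taking the supremum over $z$, we get $|\Theta(0)|\leq M\leq\sup_ka_k|\Theta(\zeta_k)|$.
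\end{proof}

The second inequality bounds the multiple integrals of the weight $\Pi_n$ defined in \eqref{def-Pi}.

\begin{lemma}
\label{lem-tree}
Assume that $\oH+2\lambda<1$. For $0\leq s<t_0\leq T\leq1$ and $n\geq1$,
\[
\int_{\{s<t_n<\cdots<t_1<t_0\}}g(z_0-z_1)\,\sigma_n^{-\oH-\lambda}\,\Pi_n\,dz_1\ldots dz_n\leq C^nT^{(n-1)(1-\oH-\lambda)}.
\]
\end{lemma}

\begin{proof}
{\em Step 1. Comparison of $\rho_j$ with $\ell_i$.} For $c\in(0,1/2]$, let
\[
A_c=\{j\leq n;\ \rho_j<c\sqrt{\sigma_j}\},\qquad E_c=\{2\leq i\leq n;\ \ell_i<4c\sqrt{\sigma_i}\}.
\]
We show that $\#A_c\leq2\#E_c$. Let $j\in A_c\setminus E_c$, and choose $i=i(j)\neq j$ such that $\|z_i-z_j\|<c\sqrt{\sigma_j}$. Then $i>j$, since $j\notin E_c$. Moreover, $\sigma_j-\sigma_i<\sigma_j/4$, and hence
\[
\ell_i\leq\|z_i-z_j\|<2c\sqrt{\sigma_i}.
\]
So $i(j)\in E_c$. If $i(j)=i(j')=i$ with $j'<j$, then $\ell_j\leq\|z_j-z_{j'}\|<4c\sqrt{\sigma_i}<4c\sqrt{\sigma_j}$, which contradicts $j\notin E_c$. So the map $j\mapsto i(j)$ is one-to-one from $A_c\setminus E_c$ into $E_c$, and the claim follows.

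We integrate the inequality $\#A_c\leq2\#E_c$ with respect to $dc/c$ on $(0,1/2)$:
\[
\sum_{j=1}^n\log_+\frac{\sqrt{\sigma_j}}{2\rho_j}\leq2\sum_{i=2}^n\log_+\frac{2\sqrt{\sigma_i}}{\ell_i}.
\]
It follows that
\begin{equation}
\label{count}
\prod_{j=1}^n\rho_j^{-2\lambda}\leq C^n\prod_{j=1}^n\sigma_j^{-\lambda}\prod_{i=2}^n\Big(1\vee\frac{\sigma_i}{\ell_i^2}\Big)^{2\lambda}.
\end{equation}

{\em Step 2. One integration.} We write $\sigma=t-s$ and $\sigma'=t'-s$, and we define
\[
\mathcal K(z',z)=\omega(\|z'-z\|)\Big(\frac{\sigma'}{\sigma'-\sigma}\Big)^{2\lambda}\sigma^{-\lambda}\,1_{\{0<\sigma<\sigma'\}}.
\]
If $\ell_i=\|z_j-z_i\|$ with $j<i$, then $\ell_i^2\geq\sigma_j-\sigma_i$. Hence \eqref{count} implies that
\begin{equation}
\label{sym}
\sigma_n^{-\oH-\lambda}\,\Pi_n\leq C^n\sigma_1^{-\lambda}\Big(\sum_{l=1}^n\sigma_l^{-\oH-\lambda}\Big)\prod_{i=2}^n\sum_{j=1}^n\mathcal K(z_j,z_i).
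\end{equation}
For $\upsilon\in\{0,\oH+\lambda\}$ and $\sigma'\leq T$, relation \eqref{int-omega} gives
\begin{equation}
\label{edge}
\int\mathcal K(z',z)\sigma^{-\upsilon}dz\leq C(\sigma')^{2\lambda}\int_0^{\sigma'}\frac{d\sigma}{(\sigma'-\sigma)^{\oH+2\lambda}\,\sigma^{\lambda+\upsilon}}\leq CT^{1-\oH-\lambda}(\sigma')^{-\upsilon}.
\end{equation}
This beta integral converges at both ends because $\oH+2\lambda<1$.

\medskip

{\em Step 3. Summation over trees.} The right-hand side of \eqref{sym} is symmetric in $z_2,\ldots,z_n$. So we can remove the ordering of $t_2,\ldots,t_n$, provided that we divide by $(n-1)!$. We expand the product into $n^{n-1}$ terms $\prod_{i=2}^n\mathcal K(z_{j(i)},z_i)$. Such a term vanishes unless $t_{j(i)}>t_i$ for all $i$, and in that case $i\mapsto j(i)$ is the parent map of a tree with root $1$.

For a fixed tree and a fixed index $l$, we integrate the variables one at a time, always choosing a leaf of the remaining tree, and we use \eqref{edge}. Each integration gives a factor $CT^{1-\oH-\lambda}$. If the leaf carries the weight $\sigma^{-\oH-\lambda}$, this weight passes to its parent. At the root, we are left with
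\[
\int_{\{s<t_1<t_0\}}g(z_0-z_1)\sigma_1^{-\oH-2\lambda}dz_1\leq C.
\]
The conclusion follows since $n\cdot n^{n-1}/(n-1)!\leq ne^n$.
\end{proof}

\end{document}
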